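\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\usepackage[capitalise,nameinlink]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\HH}{\mathcal H}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\GG}{\mathcal G}
\newcommand{\FF}{\mathcal F}
\newcommand{\MM}{\mathcal M}
\newcommand{\E}{\mathbb E}
\newcommand{\err}{\mathrm{err}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\ERM}{\mathrm{ERM}}
\newcommand{\hP}{\widehat P}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title{Characterizing the Effect of the Helly Number in Proper Learning}
\author{Claude}
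\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bousquet, Hanneke, Moran, and Zhivotovskiy (2020) showed that the cost of learning a class \emph{properly} is governed by its dual Helly number $k$. For classes of VC dimension $d$, their upper bound on the sample complexity is quadratic in $k$, while their lower bounds are logarithmic in $k$. Hanneke and Shaeiri (2026) recently improved the upper bound to $O((kd\log k+\log(1/\delta))/\eps)$, which still leaves an exponential gap in the dependence on $k$. We close this gap. We first show that $O((d\log k+\log(1/\delta))/\eps)$ examples suffice in the realizable setting. Our learner parallels an argument of Li and Zhang (2026) from noisy language generation: it takes one representative hypothesis from each of $k+1$ blocks of data, and outputs a member of their closure at noise level $1$. We then give a reduction from agnostic to realizable proper learning that loses only a constant factor. Together with a matching lower bound, this determines the worst-case proper sample complexity, when the best hypothesis has error at most $\tau$, to be
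\[
\Theta\left(\frac{\tau+\eps}{\eps^2}\left(d\log\min\left\{k,\frac1{\tau+\eps}\right\}+\log\frac1\delta\right)\right).
\]
\end{abstract}

\section{Introduction}

How much data it takes to learn a concept is one of the oldest questions in machine learning~\cite{VC74,Val84}. In many applications the answer must also have a prescribed form, such as a halfspace or a feasible setting of a model's parameters. A learner that always outputs a member of the class being learned is called \emph{proper}, and it is important to know how many extra examples this requirement costs.

We study this question in the PAC model. There is a known class $\HH$ of VC dimension $d$, and the learner receives independent labeled examples from an unknown distribution. In the \emph{realizable} setting some member of $\HH$ labels the examples perfectly, and the learner must reach error $\eps$ with probability $1-\delta$. Empirical risk minimization (ERM) is proper and needs $O((d\log(1/\eps)+\log(1/\delta))/\eps)$ examples~\cite{VC74,BEHW89}. Hanneke~\cite{Han16} removed the factor $\log(1/\eps)$ by taking a majority vote of many ERMs. However, such a vote usually lies outside $\HH$, and for some classes no proper learner can remove this factor~\cite{DS14,BHMZ20}.

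Bousquet, Hanneke, Moran, and Zhivotovskiy~\cite{BHMZ20} found the parameter behind this phenomenon. The \emph{dual Helly number} of $\HH$ is the least $k$ such that every set of examples that contradicts $\HH$ has a contradictory subset of size at most $k$. When $k$ is finite, they bounded the proper sample complexity between
\[
\Omega\left(\frac{d+\log k+\log(1/\delta)}{\eps}\right)
\qquad\text{and}\qquad
O\left(\frac{k^2\,(d\log k+\log(1/\delta))}{\eps}\right),
\]
where the lower bound is for $\eps\le 1/k$. They also gave classes for which a logarithmic factor multiplies $d$. They noted that the dependence on $k$ in the upper bound might be improvable, and left the right dependence open. The best bound we know of is due to Hanneke and Shaeiri~\cite{HS26}, who obtained $O((kd\log k+\log(1/\delta))/\eps)$ by a form of bagging. This bound beats plain ERM only when $k$ is smaller than $\log(1/\eps)$, whereas the lower bounds allow a gain for much larger $k$.

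A parallel question arises in the \emph{agnostic} setting, where the best hypothesis has error $\tau$ and the learner must come within $\eps$ of it. Hanneke, Larsen, and Zhivotovskiy~\cite{HLZ24} showed that for some classes, every proper learner with $n$ examples has excess error $\Omega(\sqrt{\tau d\log(1/\tau)/n})$. Mathiasen, Qian, and Zhivotovskiy~\cite{MQZ26} recently attained the optimal excess error $O(\sqrt{\tau d/n}+d/n)$ for every class, with an improper learner. To our knowledge, it was not known whether a bounded dual Helly number lets a proper learner attain this rate.

In this work, we determine the dependence on $k$ in both settings. Our first result is that $O((d\log k+\log(1/\delta))/\eps)$ examples suffice for realizable proper learning, which is optimal. Our learner parallels an argument of Li and Zhang~\cite{LZ26} about language generation from noisy examples. They split a noisy sample into blocks and draw one representative from each block. Every candidate language misses at most one of the representatives, so a generator that tolerates a single noisy string can finish the task. Our scheme has a similar shape, with hypotheses in the role of strings and test examples in the role of languages. The dual Helly number says exactly that a single bad representative among $k+1$ can be tolerated.

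The blocks of~\cite{LZ26} are disjoint, and the pigeonhole principle limits the number of bad representatives. Disjoint blocks would cost us a factor of $k$ in the sample size. We instead let every block contain half of the data, with a common core, and use hypercontractivity. This shows that, outside a fixed set of only $d\cdot\mathrm{poly}(k)$ examples, two representatives are rarely wrong together. Inside that set, the common core controls the error at a cost logarithmic in its size.

Our second result is that agnostic proper learning is no harder than realizable proper learning, in the following sense. For every class, a realizable proper learner with error $O(D/n)$ yields an agnostic proper learner with excess error $O(\sqrt{\tau D/n}+D/n)$. In particular, halfspaces can be learned properly at the optimal agnostic rate. Finally, we show that the resulting bounds are tight in all parameters simultaneously.

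\subsection{Other Related Work}

Combining $k+1$ hypotheses into one member of the class is already the basic step of the learner in~\cite{BHMZ20}, which applies it recursively. Subsamples with a shared part go back to Simon~\cite{Sim15} and Hanneke~\cite{Han16}. Simpler optimal improper learners include bagging~\cite{Lar23} and the majority of three ERMs~\cite{AHLZ24,RZ26}. From~\cite{AHLZ24} we borrow the idea of grouping examples by the probability that ERM errs on them. We pass from leave-one-out bounds to high-probability bounds by the suffix averaging of Aden-Ali, Cherapanamjeri, Shetty, and Zhivotovskiy~\cite{ACSZ23}.

Hopkins, Kane, Lovett, and Mahajan~\cite{HKLM22} reduce agnostic to realizable learning by running a realizable learner on many guessed samples, at the cost of a logarithmic factor. Our reduction makes such guesses one scale at a time and analyzes them by chaining. Our lower bound is a variant of the constructions in~\cite{DS14,BHMZ20,HLZ24}.

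The dual Helly number was introduced in~\cite{KLMY19} under the name coVC dimension. Language generation in the limit is due to Kleinberg and Mullainathan~\cite{KM24}, and the noisy closure is due to Raman and Raman~\cite{RR25}.

\section{Preliminaries}

We begin with the learning model and the closure operator, and end the section with our results. A class $\HH$ is a nonempty set of functions from a domain $\mathcal X$ to $\{0,1\}$, and $\ZZ=\mathcal X\times\{0,1\}$ is the set of examples. We write $[N]=\{1,\dots,N\}$. Throughout, $d\ge1$ and $k\ge2$ are integers, and the confidence parameter $\delta$ lies in $(0,1/2]$. As in~\cite{BHMZ20}, all maps and events are assumed to be measurable, which is automatic for finite domains.

\subsection{Proper Learning}

The \emph{error set} of a hypothesis $h$ is $\Err(h)=\{(x,y)\in\ZZ \mid h(x)\ne y\}$. If $\HH$ has VC dimension at most $d$, then so does its family of error sets. For a distribution $P$ on $\ZZ$, let $\err_P(h)=P(\Err(h))$ and $\tau_P=\inf_{h\in\HH}\err_P(h)$. A set or sequence of examples is \emph{realizable} if some $h\in\HH$ errs on none of them, and $P$ is realizable if $\err_P(h)=0$ for some $h\in\HH$.

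A \emph{proper learner} is a possibly randomized map from sequences of examples to $\HH$. It may depend on $\delta$. We fix an arbitrary map $\ERM$ from finite sets of examples to $\HH$ that makes no errors on its input whenever the input is realizable.

\begin{definition}[Proper sample complexity]
Let $\MM(\HH;\tau,\eps,\delta)$ be the least $n$ for which some proper learner has the following guarantee. For every $P$ with $\tau_P\le\tau$, given $n$ independent examples from $P$, its output $h$ satisfies $\err_P(h)\le\tau_P+\eps$ with probability at least $1-\delta$.
\end{definition}

We use three standard tools. The first is Sauer's lemma: a set family of VC dimension at most $d$ has at most $(e\max\{1,m/d\})^d$ traces on any set of size $m$. The second is a pair of tail bounds. A binomial variable $V$ satisfies
\begin{equation}\label{eq:chernoff}
\Pr[V\ge2a]\le e^{-a/3}\ \text{ if }\E V\le a,
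\qquad
\Pr[V\le a/2]\le e^{-a/8}\ \text{ if }\E V\ge a.
\end{equation}
If $\bar f$ is the average of $m$ independent copies of a variable $f\in[-1,1]$ with $\E|f|\le\sigma$, then Bernstein's inequality gives
\begin{equation}\label{eq:bernstein}
\Pr\bigl[|\bar f-\E f|>\eta\bigr]\le2e^{-m\eta^2/(4\sigma)}\qquad\text{for }0<\eta\le\sigma.
\end{equation}
The third is a consequence of Bonami's hypercontractive inequality~\cite{Bon70}.

\begin{theorem}[Small-set expansion, Section 9.5 in~\cite{OD14}]\label{thm:sse}
Let $\rho\in[0,1]$ and generate $X,X'\in\{0,1\}^N$ independently across coordinates, as follows. With probability $\rho$ the two coordinates equal one common fair bit, and otherwise they are independent fair bits. Then every $A\subseteq\{0,1\}^N$ satisfies
\[
\Pr[X\in A\text{ and }X'\in A]\le\Pr[X\in A]^{2/(1+\rho)}.
\]
\end{theorem}

\subsection{Helly Numbers and Noisy Closure}

\begin{definition}[Dual Helly number~\cite{KLMY19,BHMZ20}]
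The dual Helly number of $\HH$ is the least $k$ such that every unrealizable set of examples has an unrealizable subset of size at most $k$.
\end{definition}

The known upper bounds are stated for the following parameter, which is never larger than a dual Helly number $k\ge 2$ (Lemma 5 in~\cite{BHMZ20}) and is finite for more classes.

\begin{definition}[Projection number~\cite{BHMZ20}]
The projection number of $\HH$ is the least $k\ge2$ with the following property. For every finite list of hypotheses from $\HH$, some $h\in\HH$ agrees with the majority vote of the list at every point where less than a $1/k$ fraction of the list dissents.
\end{definition}

To each example $z$, associate the ``language'' $L_z=\{h\in\HH \mid z\notin\Err(h)\}$. The next definition is the noisy closure of~\cite{RR25} for this collection of languages, except that we allow repetitions and take an empty intersection to be $\HH$.

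\begin{definition}[Closure at noise level $1$]
For $h_0,\dots,h_k\in\HH$, let $\langle h_0,\dots,h_k\rangle_1$ be the intersection of all $L_z$ such that $h_j\notin L_z$ for at most one index $j$.
\end{definition}

Thus a member of the closure can err on an example only if at least two of the $h_j$ do. The following observation is all that we use about $k$.

\begin{lemma}\label{lem:closure}
If $\HH$ has dual Helly number at most $k$ or projection number at most $k$, then $\langle h_0,\dots,h_k\rangle_1\ne\emptyset$ for all $h_0,\dots,h_k\in\HH$.
\end{lemma}
\begin{proof}
Let $S$ be the set of examples on which at most one $h_j$ errs. We must show that $S$ is realizable. Any $k$ examples of $S$ rule out at most $k$ of the $k+1$ indices, so they are realizable. This proves the claim for the dual Helly number. For the projection number, let $(x,y)\in S$. The majority vote at $x$ is $y$, and at most a $1/(k+1)$ fraction of the list dissents. Hence the hypothesis given by the definition is correct on all of $S$.
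\end{proof}

\subsection{Our Results}

We start with the realizable setting, where we remove the polynomial dependence on $k$ from the bounds of~\cite{BHMZ20,HS26}.

\begin{restatable}{theorem}{realizable}\label{thm:realizable}
Let $\HH$ have VC dimension at most $d$, and dual Helly number or projection number at most $k$. For every $n\ge1$ and $\delta$, there is a proper learner such that for every realizable $P$, its output $h$ on $n$ examples satisfies
\[
\err_P(h)=O\left(\frac{d\log k+\log(1/\delta)}{n}\right)
\]
with probability at least $1-\delta$. The implied constant is absolute.
\end{restatable}

The learner makes $O(k\log(1/\delta))$ calls to $\ERM$ and selects $O(\log(1/\delta))$ elements of closures. Recall that \emph{every} class with finite dual Helly number $k$ needs $\Omega((d+\log k+\log(1/\delta))/\eps)$ examples for small $\eps$ and $\delta$, where $d$ is its VC dimension (Theorem 10 in~\cite{BHMZ20}). So for bounded $d$, \cref{thm:realizable} is tight for each such class individually.

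Our agnostic result applies to any class with a good realizable learner. For $D\ge1$, say that $\HH$ has \emph{proper rate $D$} with constant $c_0\ge1$ if, for all $n\ge1$ and $\delta$, some proper learner with $n$ examples has error at most $c_0(D+\ln(1/\delta))/n$ with probability at least $1-\delta$ on every realizable distribution.

\begin{restatable}{theorem}{agnostic}\label{thm:agnostic}
Let $\HH$ have proper rate $D$ with constant $c_0$. For every $n\ge1$ and $\delta$, there is a proper learner such that for every $P$, its output $h$ on $n$ examples satisfies
\[
\err_P(h)\le\tau_P+O\left(\sqrt{\frac{\tau_P(D+\log(1/\delta))}{n}}+\frac{D+\log(1/\delta)}{n}\right)
\]
with probability at least $1-\delta$. The implied constant depends only on $c_0$.
\end{restatable}

This learner does not need to know $\tau_P$, but it is not computationally efficient. \Cref{thm:realizable} lets us take $D=d\ln(k+1)$. For halfspaces in $\mathbb R^m$, \cite{BHMZ20} proved that the support vector machine has realizable sample complexity $O((m+\log(1/\delta))/\eps)$, so we can take $D=m$.

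\begin{corollary}
Halfspaces in $\mathbb R^m$ are properly learnable from $n$ examples with excess error $O\bigl(\sqrt{\tau_P(m+\log(1/\delta))/n}+(m+\log(1/\delta))/n\bigr)$, with probability at least $1-\delta$.
\end{corollary}

Our last theorem collects these bounds and shows that they cannot be improved. The case $\tau=0$ is the realizable setting.

\begin{restatable}{theorem}{full}\label{thm:full}
Let $\tau\ge0$ and $\eps>0$ satisfy $\tau+\eps\le1/52$, and let $\delta\le1/13$. The supremum of $\MM(\HH;\tau,\eps,\delta)$ over all classes of VC dimension at most $d$ and dual Helly number at most $k$ is
\[
\Theta\left(\frac{\tau+\eps}{\eps^2}\left(d\log\min\left\{k,\frac1{\tau+\eps}\right\}+\log\frac1\delta\right)\right),
\]
with absolute constants. The same holds for the projection number.
\end{restatable}

\section{Realizable proper learning}\label{sec:realizable}

This section proves \cref{thm:realizable}. We first analyze a one-step learner on a fixed sequence of examples, and then convert that analysis into a PAC bound. Throughout the section, $\HH$ satisfies the hypotheses of the theorem.

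\begin{definition}[Block learner]
On input $z_1,\dots,z_N$, the block learner $B$ proceeds as follows.
\begin{enumerate}
\item Independently mark each index as \emph{core}, \emph{optional}, or \emph{discarded}, with probability $1/3$ each. Let $T$ be the set of core indices.
\item For $j=0,\dots,k$, form a block $X_j$ consisting of $T$ and each optional index independently with probability $1/2$. Its representative is $h_j=\ERM(\{z_i \mid i\in X_j\})$.
\item Output an element of $\langle h_0,\dots,h_k\rangle_1$, chosen by a fixed rule.
\end{enumerate}
\end{definition}

The last step is possible by \cref{lem:closure}. Permuting the input does not change the distribution of the output.

Fix a realizable sequence $z_1,\dots,z_N$. For $h\in\HH$, let $F(h)=\{i\in[N] \mid z_i\in\Err(h)\}$. The family $\FF=\{F(h) \mid h\in\HH\}$ has VC dimension at most $d$. The next lemma is a form of the usual $\eps$-net argument. It says that a hypothesis that is correct on a random subset makes few errors inside any small set chosen in advance.

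\begin{lemma}\label{lem:net}
Fix $R\subseteq[N]$ and $q\in(0,1)$, and let $b=1/(1-q)$. Let $Y\subseteq[N]$ contain each index independently with probability $q$. If $F$ is a random member of $\FF$ that is always disjoint from $Y$, then
\[
\E|F\cap R|\le d\log_b\bigl(e\max\{1,|R|/d\}\bigr).
\]
\end{lemma}
\begin{proof}
Summing over the traces $A$ of $\FF$ on $R$, we always have
\[
b^{|F\cap R|}\le\sum_A b^{|A|}\,\mathbf 1[A\cap Y=\emptyset],
\]
since $F\cap R$ is one of these traces. Each summand has expectation $1$. The claim follows from Sauer's lemma and Jensen's inequality.
\end{proof}

Let $X$ be a uniformly random subset of $[N]$, and let $h_X=\ERM(\{z_i \mid i\in X\})$. Define
\[
p_i=\Pr[i\in F(h_X)]\qquad\text{and}\qquad R_\theta=\{i\in[N] \mid p_i\ge\theta\}.
\]
These depend on the sequence and on the map $\ERM$, but not on the coins of $B$. They are used only in the analysis.

\begin{lemma}\label{lem:levels}
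For every $\theta\in(0,1]$, we have
\[
|R_\theta|\le\frac{9d}{\theta^2}\qquad\text{and}\qquad
\sum_{i\notin R_\theta}p_i^{6/5}\le\theta^{1/5}d\,\bigl(50+4\log_2(1/\theta)\bigr).
\]
\end{lemma}
\begin{proof}
Let $u=|R_\theta|/d$. Since $F(h_X)$ is disjoint from $X$, \cref{lem:net} with $q=1/2$ gives
\[
\theta ud\le\sum_{i\in R_\theta}p_i=\E|F(h_X)\cap R_\theta|\le d\log_2(e\max\{1,u\}).
\]
If $u\ge1$, then $\log_2(eu)\le3\sqrt u$, and so $u\le9/\theta^2$. This bound is trivial if $u<1$, which proves the first claim. Substituting it back, we obtain for every $\theta\in(0,1]$ that
\begin{equation}\label{eq:levelmass}
\sum_{i\in R_\theta}p_i\le d\log_2(9e/\theta^2)\le d\,\bigl(5+2\log_2(1/\theta)\bigr).
\end{equation}
For the second claim, group the indices outside $R_\theta$ with $p_i>0$ according to the integer $j\ge0$ for which $\theta\,32^{-j-1}\le p_i<\theta\,32^{-j}$. In group $j$, we have $p_i^{6/5}\le\theta^{1/5}2^{-j}p_i$. Applying \eqref{eq:levelmass} at the threshold $\theta\,32^{-j-1}$ gives
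\[
\sum_{i\notin R_\theta}p_i^{6/5}
\le\theta^{1/5}d\sum_{j\ge0}2^{-j}\bigl(5+2\log_2(1/\theta)+10(j+1)\bigr)
=\theta^{1/5}d\,\bigl(50+4\log_2(1/\theta)\bigr).\qedhere
\]
\end{proof}

We now come to the main step. There are about $k^2$ pairs of representatives, and any pair can cause an error. We pay for this union bound by lowering the threshold $\theta$ to $1/\mathrm{poly}(k)$, which costs only a factor of $\log k$ in \cref{lem:net}.

\begin{lemma}\label{lem:main}
On every realizable sequence, the output $h$ of $B$ satisfies $\E|F(h)|\le100\,d\log_2(k+1)$.
\end{lemma}
\begin{proof}
Let $\theta=(k+1)^{-10}$. We count the errors inside and outside $R_\theta$ separately.

Every block contains $T$, so every representative is correct on $T$, and hence so is $h$. The set $R_\theta$ is fixed, and $T$ contains each index independently with probability $1/3$. By \cref{lem:net,lem:levels},
\[
\E|F(h)\cap R_\theta|\le d\log_{3/2}(9e/\theta^2)\le d\,\bigl(10+40\log_2(k+1)\bigr).
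\]

Next consider two blocks $X_a$ and $X_b$ with $a\ne b$, viewed as vectors in $\{0,1\}^N$. With probability $2/3$, a given index is core or discarded, in which case the two coordinates equal one common fair bit. Otherwise the index is optional, and they are independent fair bits. So \cref{thm:sse} applies with $\rho=2/3$. For each $i$, we use it on the set $A=\{X \mid i\in F(h_X)\}$, which has measure $p_i$, and obtain
\[
\Pr[i\in F(h_a)\cap F(h_b)]\le p_i^{6/5}.
\]
Since $h$ lies in the closure at noise level $1$, it errs on $z_i$ only if two representatives do. By \cref{lem:levels} and the inequality $\binom{k+1}{2}\theta^{1/5}\le1/2$,
\[
\E|F(h)\setminus R_\theta|\le\binom{k+1}{2}\sum_{i\notin R_\theta}p_i^{6/5}\le d\,\bigl(25+20\log_2(k+1)\bigr).
\]
Adding the two bounds proves the lemma.
\end{proof}

It remains to pass to independent samples. The martingale argument below follows~\cite{ACSZ23}. Their final step is a vote, which we replace by validation in order to stay proper.

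\realizable*
\begin{proof}
For a sequence $S$ and an example $z$, let $\ell(S,z)$ be the probability that $B(S)$ errs on $z$. This is symmetric in the entries of $S$. Let $\Gamma=300\,d\log_2(k+1)$. Consider a realizable sequence $W=(z_1,\dots,z_N)$, and let $W_{-i}$ be $W$ without its $i$th entry. The output $B(W_{-i})$ is distributed as $B(W)$ conditioned on index $i$ being discarded, an event of probability $1/3$. Thus \cref{lem:main} gives
\begin{equation}\label{eq:loo}
\sum_{i=1}^N\ell(W_{-i},z_i)\le3\sum_{i=1}^N\ell(W,z_i)\le\Gamma.
\end{equation}

The theorem is trivial for $n<3$, so let $m=\lfloor n/3\rfloor\ge1$, and let $z_1,\dots,z_{2m}$ be the first $2m$ examples. They are almost surely realizable. For $m<t\le2m$, define
\[
\xi_t=\ell(z_{1:t-1},z_t)\qquad\text{and}\qquad r_t=\E[\xi_t\mid z_{1:t-1}].
\]
Then $r_t$ is the error of $B(z_{1:t-1})$ under $P$, averaged over the coins of $B$.

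Condition on the multiset $\{z_1,\dots,z_t\}$ and on $z_{t+1},\dots,z_{2m}$. This determines $\xi_s$ for all $s>t$, and it leaves $z_t$ uniform in the multiset. By \eqref{eq:loo}, the conditional mean of $\xi_t$ is at most $\Gamma/m$. Using $e^x\le1+2x$ on $[0,1]$ for $t=m+1,\dots,2m$ in turn, we get $\E\exp(\sum_t\xi_t)\le e^{2\Gamma}$. Using $e^{-x}\le1-x/2$ on $[0,1]$ and conditioning on prefixes instead, we get $\E\exp(\sum_t(r_t/2-\xi_t))\le1$. The Cauchy--Schwarz inequality now gives $\E\exp(\sum_tr_t/4)\le e^{\Gamma}$. So with probability at least $1-\delta/3$,
\begin{equation}\label{eq:suffix}
\frac1m\sum_tr_t\le\frac\eta2,\qquad\text{where }\eta=\frac{8(\Gamma+\ln(3/\delta))}{m}.
\end{equation}

The learner draws $J=\lceil\log_2(3/\delta)\rceil$ candidates, each by choosing a uniform $t\in\{m+1,\dots,2m\}$ and running $B(z_{1:t-1})$ with fresh coins. It outputs the candidate with the fewest errors on the next $m$ examples. Given a sample satisfying \eqref{eq:suffix}, each candidate independently has error at most $\eta$ with probability at least $1/2$. Hence some candidate does, except with probability $\delta/3$. By \eqref{eq:chernoff}, except with probability $(J+1)e^{-\eta m/3}\le\delta/3$, this candidate has validation error below $2\eta$, and every candidate with error above $4\eta$ has validation error above $2\eta$. The output then has error at most $4\eta$.
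\end{proof}

\section{Agnostic proper learning}\label{sec:agnostic}

We now prove \cref{thm:agnostic}, followed by the lower bound that completes \cref{thm:full}. Until the lower bound, $\HH$ has proper rate $D$ with constant $c_0$, and implied constants may depend on $c_0$. Let $A_\gamma$ denote the corresponding realizable learner with failure probability $\gamma$, defined arbitrarily on the empty input.

The plan is as follows. Let $M$ be the error set of a nearly optimal hypothesis, and think of the examples in $M$ as noise. If we could delete the noise, then $A_\gamma$ would finish the task. Guessing all the noisy examples at once takes too many attempts. However, given a set $G$ that approximates $M$, few guesses suffice to find an approximation that is twice as accurate.

\begin{definition}[Refinement]
Given $0<\alpha\le\nu\le2$ and $\gamma\in(0,1/2]$, let
\[
\beta=\frac{\alpha}{2\nu},\qquad
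N=\left\lceil\frac{16c_0(D+\ln(1/\gamma))}{\alpha}\right\rceil,\qquad
K=\left\lceil2\beta^{-15\alpha N}\ln(1/\gamma)\right\rceil.
\]
To \emph{refine} a set $G\subseteq\ZZ$, draw $N$ examples from $P$ and perform $K$ independent trials on them. A trial keeps each example outside $G$ with probability $1/2$ and each example in $G$ with probability $\beta$, independently, and runs $A_\gamma$ on the kept examples. The result is the list of the $K$ outputs.
\end{definition}

Since $\alpha N=O(D+\ln(1/\gamma))$ and $\beta\le1/2$, we have
\begin{equation}\label{eq:listsize}
\ln K=O\bigl((D+\ln(1/\gamma))\ln(1/\beta)\bigr).
\end{equation}

\begin{lemma}\label{lem:refine}
Let $M=\Err(h^\star)$ for some $h^\star\in\HH$, and suppose that $P(M)\le\nu$ and $P(G\sd M)\le6\alpha$. With probability at least $1-7\gamma$, refining $G$ produces a hypothesis $h$ with $P(\Err(h)\setminus M)\le\alpha$.
\end{lemma}
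\begin{proof}
Call a trial successful if its output satisfies this inequality. Let $\pi=1-P(M)$. If $\pi\le\alpha$, then every trial succeeds, so assume that $\pi>\alpha$.

We compare with an \emph{ideal} trial, which keeps each example outside $M$ with probability $1/2$ and keeps nothing in $M$. By \eqref{eq:chernoff}, it keeps more than $\pi N/4$ examples, except with probability $e^{-\pi N/16}\le\gamma$. Given the kept positions, the kept examples are independent draws from $P(\,\cdot\mid\ZZ\setminus M)$, which is realizable. So except with a further probability $\gamma$, the output $h$ satisfies
\[
P(\Err(h)\setminus M)\le\pi\cdot\frac{c_0(D+\ln(1/\gamma))}{\pi N/4}\le\alpha.
\]
By Markov's inequality, with probability at least $1-4\gamma$ the sample is such that an ideal trial on it succeeds with probability at least $1/2$. By \eqref{eq:chernoff}, with probability at least $1-2\gamma$ the sample has at most $12\alpha N$ examples in $G\sd M$ and at most $2\nu N$ examples in $M$. Fix a sample with all of these properties.

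Let $I$ be any set of positions that the ideal trial can keep. Consider the probability that a real trial keeps exactly $I$, divided by the same probability for the ideal trial. This ratio is a product over positions. A position outside $G\cup M$ contributes $1$, a position in $G\sd M$ contributes at least $\beta$, and a position in $G\cap M$ contributes $1-\beta\ge e^{-2\beta}$. The ratio is therefore at least
\[
\beta^{12\alpha N}e^{-4\beta\nu N}=\beta^{12\alpha N}e^{-2\alpha N}\ge\beta^{15\alpha N},
\]
where we used $\beta^3\le1/8\le e^{-2}$. Hence each real trial succeeds with probability at least $\beta^{15\alpha N}/2$, and all $K$ trials fail with probability at most $\gamma$.
\end{proof}

Repeated refinement produces lists whose sizes grow much more slowly than their accuracy improves. This allows us to select from the last list by chaining.

\begin{lemma}\label{lem:known}
For all $\tau\in[0,1]$ and $\eps\in(0,1]$, we have
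\[
\MM(\HH;\tau,\eps,\delta)\le C\,\frac{\tau+\eps}{\eps^2}\bigl(D+\ln(1/\delta)\bigr),
\]
where $C\ge1$ depends only on $c_0$.
\end{lemma}
\begin{proof}
Let $\nu=\tau+\eps$, $\Lambda=D+\ln(1/\delta)$, and $J=\lceil\log_2(4\nu/\eps)\rceil$. For $0\le j\le J$, set $\alpha_j=\nu2^{-j}$ and $\gamma_j=\delta2^{-j-5}$. Note that $\eps/8<\alpha_J\le\eps/4$.

We first describe the learner. Start with $\GG_{-1}=\{\emptyset\}$. For $j=0,\dots,J$, refine every $G\in\GG_{j-1}$ with parameters $(\alpha_j,\nu,\gamma_j)$, using one fresh sample shared by all refinements at this level. Let $\GG_j$ consist of the error sets of all resulting hypotheses. At level $j$ we have $\beta=2^{-j-1}$ and $D+\ln(1/\gamma_j)=O(\Lambda(j+1))$, so \eqref{eq:listsize} gives
\begin{equation}\label{eq:entropy}
\ln|\GG_j|=O\bigl(\Lambda(j+1)^3\bigr).
\end{equation}
The number of examples used so far is $O(\sum_{j\le J}\Lambda(j+1)2^j/\nu)=O(\Lambda4^J/\nu)=O(\Lambda\nu/\eps^2)$.

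Next, draw $m=\lceil C_1\Lambda\nu/\eps^2\rceil$ fresh examples for a large constant $C_1$, and let $\hP$ be their empirical distribution. A \emph{chain} is a sequence $G_{-1},G_0,\dots,G_J$ with $G_j\in\GG_j$. It is \emph{admissible} if $\hP(G_j\sd G_{j-1})\le18\alpha_j$ for all $0\le j\le J$. The learner picks an admissible chain minimizing $\hP(G_J)$ and outputs a hypothesis with error set $G_J$. If no chain is admissible, its output is arbitrary.

We now show that the lists contain a good chain. Fix $P$ with $\tau_P\le\tau$, choose $h^\star\in\HH$ with $\err_P(h^\star)\le\tau_P+\alpha_J$, and let $M=\Err(h^\star)$. Then $P(M)\le\nu$. We inductively find $G_j^\star\in\GG_j$ such that
\begin{equation}\label{eq:goodchain}
P(G_j^\star\setminus M)\le\alpha_j\qquad\text{and}\qquad P(G_j^\star\sd M)\le3\alpha_j.
\end{equation}
At step $j$ we have $P(G_{j-1}^\star\sd M)\le6\alpha_j$. For $j=0$ this holds because $G_{-1}^\star=\emptyset$, and for $j>0$ it holds by induction. So \cref{lem:refine} provides $G_j^\star$ satisfying the first inequality, except with probability $7\gamma_j$. Since $G_j^\star$ is the error set of a member of $\HH$, we have $P(G_j^\star)\ge\tau_P\ge P(M)-\alpha_J$. Therefore
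\[
P(M\setminus G_j^\star)=P(G_j^\star\setminus M)+P(M)-P(G_j^\star)\le2\alpha_j,
\]
which gives the second inequality. It also follows that $P(G_j^\star\sd G_{j-1}^\star)\le9\alpha_j$.

To analyze the selection step, condition on the lists and let $\eta_j=\eps/(8(j+1)^2)$. Then $\eta_j\le\alpha_j$ and $\sum_j\eta_j\le\eps/4$. For a pair $(G,G')\in\GG_j\times\GG_{j-1}$, consider the following statements.
\begin{enumerate}
\item[(a)] If $P(G\sd G')\le9\alpha_j$, then $\hP(G\sd G')\le18\alpha_j$.
\item[(b)] If $P(G\sd G')>36\alpha_j$, then $\hP(G\sd G')>18\alpha_j$.
\item[(c)] If $P(G\sd G')\le36\alpha_j$, then $|(\hP-P)(G)-(\hP-P)(G')|\le\eta_j$.
\end{enumerate}
By \eqref{eq:chernoff}, and by \eqref{eq:bernstein} with $f=\mathbf 1_G-\mathbf 1_{G'}$, the probability that any of them fails is at most $4\exp(-m\eta_j^2/(144\alpha_j))$. Since $(j+1)^7=O(2^j)$, \eqref{eq:entropy} shows that for large enough $C_1$,
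\[
\frac{m\eta_j^2}{144\alpha_j}\ge\frac{C_1\Lambda\,2^j}{9216\,(j+1)^4}\ge\ln\frac{|\GG_j|\,|\GG_{j-1}|}{\gamma_j}.
\]
So all three statements hold for all pairs at level $j$, except with probability $4\gamma_j$. The total failure probability is at most $11\sum_j\gamma_j<\delta$.

Suppose that nothing fails. By (a), the good chain is admissible. By (b) and (c), telescoping from $G_{-1}=\emptyset$, every admissible chain satisfies $|\hP(G_J)-P(G_J)|\le\eps/4$. The selected chain thus has
\[
P(G_J)\le P(G_J^\star)+\eps/2\le P(M)+\alpha_J+\eps/2\le\tau_P+\eps,
\]
where the second step uses \eqref{eq:goodchain}.
\end{proof}

The learner above is given an upper bound on $\tau_P$. We remove this requirement by estimating $\tau_P$ first.

\agnostic*
\begin{proof}
Let $\Lambda=D+\ln(1/\delta)$ and $m=\lfloor n/3\rfloor$, and split the data into three parts of size $m$. With $C$ as in \cref{lem:known}, let $\sigma_0=2C\Lambda/m$. The claim is trivial if $m=0$ or $\sigma_0>1$. Otherwise, define $\sigma_a=\min\{1,2^a\sigma_0\}$ for $a=0,1,\dots$, stopping when $\sigma_a=1$.

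For each $a$, run the learner of \cref{lem:known} with $\tau=\eps=\sigma_a$ on the first part, which is large enough, and call the output $g_a$. Say that $a$ \emph{passes} if $g_a$ has empirical error at most $4\sigma_a$ on the second part. The last index always passes. Let $\hat a$ be the least index that passes, and set $\hat\tau=\min\{1,8\sigma_{\hat a}\}$.

Let $a^\star$ be the least index with $\sigma_{a^\star}\ge\tau_P$. Except with probability $\delta$, we have $\err_P(g_{a^\star})\le2\sigma_{a^\star}$. By \eqref{eq:chernoff}, $a^\star$ then passes, except with probability $e^{-2m\sigma_0/3}\le\delta$. Also by \eqref{eq:chernoff}, the probability that some index with $\err_P(g_a)>8\sigma_a$ passes is at most $\sum_{a\ge0}e^{-2^am\sigma_0}\le\delta$. Outside these events,
\[
\tau_P\le\err_P(g_{\hat a})\le\hat\tau\le8\sigma_{a^\star}\le16\tau_P+8\sigma_0.
\]
Finally, run the learner of \cref{lem:known} on the third part with $\tau=\hat\tau$ and $\eps=\sqrt{\hat\tau\sigma_0}$. Since $\sigma_0\le\hat\tau$, we have $\eps\le\hat\tau$, so it needs at most $2C\Lambda/\sigma_0=m$ examples. Except with probability $\delta$, its excess error is at most $\sqrt{(16\tau_P+8\sigma_0)\sigma_0}=O(\sqrt{\tau_P\Lambda/n}+\Lambda/n)$. Replacing $\delta$ by $\delta/4$ completes the proof.
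\end{proof}

We now turn to the lower bound. The hard class forces the learner to choose one point from each of $d$ rows, and the best point in each row is only slightly lighter than the others.

\begin{lemma}\label{lem:lower}
For parameters as in \cref{thm:full}, there is a finite class $\HH$ with VC dimension at most $d$ and dual Helly number at most $k$ such that
\[
\MM(\HH;\tau,\eps,\delta)=\Omega\left(\frac{\tau+\eps}{\eps^2}\left(d\log\min\left\{k,\frac1{\tau+\eps}\right\}+\log\frac1\delta\right)\right).
\]
\end{lemma}
\begin{proof}
It suffices to prove each of the two terms for some class. Let $\Delta=13\eps$ and $u=\tau+\Delta$, so that $\tau+\eps\le u\le13(\tau+\eps)\le1/4$. Let $s=\min\{k,\lfloor1/(2u)\rfloor\}\ge2$. Since $1/(\tau+\eps)\le52\lfloor1/(2u)\rfloor\le\lfloor1/(2u)\rfloor^7$, we have $\ln s\ge\frac17\ln\min\{k,1/(\tau+\eps)\}$.

Take the domain $\{*\}\cup([d]\times[s])$. For each $a\in[s]^d$, let $h_a$ equal $1$ exactly on the points $(i,a_i)$, and let $\HH$ consist of these functions. A shattered set avoids $*$ and has at most one point in each row, so the VC dimension is at most $d$. An unrealizable set must contain the example $(*,1)$, or one point with both labels, or two positive examples in one row, or a whole row of negative examples. So the dual Helly number is at most $s\le k$.

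Let $P_a$ give every point the label $0$. It puts mass $\tau/d$ on each point $(i,a_i)$, mass $u/d$ on every other grid point, and the remaining mass on $*$. The grid has mass at most $su\le1/2$. We have
\[
\err_{P_a}(h_b)=\tau+\frac\Delta d\,\bigl|\{i \mid b_i\ne a_i\}\bigr|,
\]
and in particular $\tau_{P_a}=\tau$.

For the first term, suppose that $n\le du\ln s/(4\Delta^2)$. Choose $a$ uniformly, and let $h_b$ be the output of a proper learner on $n$ examples from $P_a$. Fix a row $i$ and all coordinates of $a$ other than $a_i$. Let $Q$ be obtained from $P_a$ by moving mass $\Delta/d$ from $*$ to $(i,a_i)$. Then $Q$ does not depend on $a_i$, and it gives both of these points mass at least $u/d$. Hence $\chi^2(P_a\,\|\,Q)\le2\Delta^2/(du)$. The likelihood ratio of $P_a^n$ to $Q^n$ therefore has second moment at most $e^{2n\Delta^2/(du)}\le\sqrt s$ under $Q^n$. Two applications of the Cauchy--Schwarz inequality give
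\[
\Pr[b_i=a_i]\le\frac1s\sum_{j=1}^s s^{1/4}\sqrt{\Pr\nolimits_{Q^n}[b_i=j]}\le s^{-1/4}<\frac{11}{13}.
\]
So the fraction of rows with $b_i\ne a_i$ has mean above $2/13$, and it exceeds $1/13$ with probability above $1/12$. Thus for some $a$, the excess error exceeds $\Delta/13=\eps$ with probability above $\delta$. This proves the first term.

For the second term, use the same construction with one row of two points, and call the two distributions $P_1$ and $P_2$. Choosing the wrong hypothesis gives excess error $\Delta>\eps$. The affinity $\lambda=\sum_z\sqrt{P_1(z)P_2(z)}$ satisfies
\[
\lambda=1-(\sqrt u-\sqrt\tau)^2\ge1-\Delta^2/u\ge e^{-2\Delta^2/u}.
\]
The learner's two failure probabilities sum to at least $\sum_S\min\{P_1^n(S),P_2^n(S)\}$, which is at least $\lambda^{2n}/2$ by Le Cam's inequality. Hence $4\delta\ge e^{-4n\Delta^2/u}$, so $n\ge u\ln(1/(4\delta))/(4\Delta^2)$. Since $\delta\le1/13$, this proves the second term.
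\end{proof}

Putting the pieces together gives the worst-case sample complexity.

\full*
\begin{proof}
Let $\nu=\tau+\eps$. By \cref{thm:realizable}, every class under consideration has proper rate $d\ln(k+1)$ with an absolute constant. \Cref{lem:known} then gives the upper bound with $\log k$.

The upper bound with $\log(1/\nu)$ is the known guarantee for ERM. Li, Long, and Srinivasan~\cite{LLS01} showed that with $O((d\log(1/\nu)+\log(1/\delta))/(\alpha^2\nu))$ examples, with probability at least $1-\delta$, every $h\in\HH$ has empirical error $\widehat{\err}(h)$ satisfying
\[
|\widehat{\err}(h)-\err_P(h)|\le\alpha\bigl(\widehat{\err}(h)+\err_P(h)+\nu\bigr).
\]
Take $\alpha=\eps/(32\nu)$ and $h^\star$ with $\err_P(h^\star)\le\tau_P+\eps/2\le\nu$. Then $\widehat{\err}(h^\star)\le\err_P(h^\star)+6\alpha\nu\le2\nu$, and so any minimizer of the empirical error has true error at most $\err_P(h^\star)+16\alpha\nu\le\tau_P+\eps$.

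The lower bound is \cref{lem:lower}. Its class also has projection number at most $k$, by Lemma 5 in~\cite{BHMZ20}.
\end{proof}

\section{Closing Remarks}

The dual Helly number measures how many hypotheses are needed to outvote a single mistake without leaving the class. We have shown that one such vote is enough for an optimal leave-one-out bound, and that the worst-case price of properness is a factor of $\log k$ on the VC dimension, with or without noise. Two questions remain. For an individual class of large VC dimension, the realizable sample complexity is still only known to lie between order $(d+\log k)/\eps$ and order $(d\log k)/\eps$, and both ends occur. It would also be interesting to attain the agnostic bound with polynomially many calls to an ERM oracle and a closure oracle.

\end{document}
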